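\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hl}{(-\Delta)^{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ds}{(\partial_\eta)_s}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Sharp differential inequalities for overdetermined problems\\ with the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\geq1$, $s\in(0,1)$, and let $u$ solve
\[
\hl u=1\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega,
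\]
where $\Omega$ is an \emph{arbitrary} bounded open set. We prove that $-\Delta(u^{1/s})$ is bounded from below by the constant value that it takes for balls, and that equality at one point forces $\Omega$ to be a ball up to a null set. This gives a sharp pointwise comparison between $u$ and the classical torsion function. It also gives theorems of Serrin type in which the extra condition is a single scalar inequality. In the plane we find a subharmonic $P$-function for every $s$, which reduces to Weinberger's for $s=1$. In exterior sets the method shows that, among compact sets of given Newtonian capacity (logarithmic capacity if $N=2$), the ball maximizes each Riesz capacity with exponent in $(N-2,N)$. For $N=2$ and exponent $1$ this was conjectured by P\'olya and Szeg\H{o} in 1945. The proofs use osculating balls and an identity for their Green and Poisson kernels.
\end{abstract}

\section{Introduction}
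For a bounded open set $\Omega\subset\R^N$, let $v\in H^1_0(\Omega)$ be the torsion function,
\begin{equation}\label{eq:v}
-\Delta v=1\quad\text{in }\Omega .
\end{equation}
Serrin \cite{Se} used moving planes to show that a smooth connected $\Omega$ is a ball if the outer normal derivative $\partial_\eta v$ is constant. Weinberger \cite{We} gave a second proof, based on the subharmonicity of the $P$-function $|\nabla v|^2+\frac2Nv$. His argument says something about every domain: it produces inequalities that are sharp for balls, and Serrin's theorem is their equality case.

We consider the same questions for the fractional Laplacian $\hl$, $s\in(0,1)$, the operator with symbol $|\xi|^{2s}$. The fractional torsion function $u$ of $\Omega$ is the weak solution of
\begin{equation}\label{eq:u}
\left\{\begin{aligned}
\hl u&=1&&\text{in }\Omega;\\
u&=0&&\text{in }\R^N\setminus\Omega.
\end{aligned}\right.
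\end{equation}
For a ball $B_R(c)$ it is
\[
\gamma\,\big(R^2-|x-c|^2\big)_+^s,\qquad
\gamma=\gamma_{N,s}:=\frac{4^{-s}\,\Gamma(\frac N2)}{\Gamma(\frac N2+s)\Gamma(1+s)}.
\]
Fall and Jarohs \cite{FJ} proved that a $C^2$ set $\Omega$ is a ball if
\[
\ds u(x):=-\lim_{t\to0^+}\frac{u(x-t\eta(x))}{t^s}
\]
is constant on $\partial\Omega$ and $u/\dist(\cdot,\partial\Omega)^s\in C^1(\overline\Omega)$. The case $N=2$, $s=\frac12$ had been treated in \cite{DGV}. Later work includes exterior sets \cite{SV}, quantitative stability \cite{DPTV} and an approach by continuous Steiner symmetrization \cite{DM}. These proofs all use reflections or rearrangements. To our knowledge, no $P$-function has been found for \eqref{eq:u}, and not even a sharp counterpart of the identity $\int_{\partial\Omega}|\partial_\eta v|=|\Omega|$.

The observation behind this paper is that the function
\begin{equation}\label{eq:w}
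w:=(u/\gamma)^{1/s}
\end{equation}
satisfies \emph{local} differential inequalities in every open set, with equality for balls.

\begin{thm}\label{main}
Let $N\geq1$, $s\in(0,1)$, and let $\Omega\subset\R^N$ be a bounded open set. Then
\begin{equation}\label{eq:main}
-\Delta w\geq 2N\quad\text{in }\Omega,
\end{equation}
and consequently
\begin{equation}\label{eq:comp}
u\geq\gamma\,(2Nv)^s\quad\text{in }\Omega .
\end{equation}
If equality holds in \eqref{eq:main} or \eqref{eq:comp} at one point of $\Omega$, then $\Omega$ is a ball up to a set of measure zero.
\end{thm}

No regularity, convexity or connectedness is assumed. The exponent $1/s$ is optimal, since no higher power of $u$ is superharmonic when $\Omega$ is a ball.

The closest results known to us are the following. De Nitti, Fern\'andez-Real, Grube and Prasad \cite{DFGP} recently proved that the first Dirichlet eigenfunction of $\hl$ is itself superharmonic in any open set. For convex $\Omega$ and $s=\frac12$, concavity of $u$ is due to Kulczycki \cite{Ku} in the plane; see \cite{LS,PC} for recent concavity and power concavity theorems in convex domains.

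At the boundary, Theorem \ref{main} shows that one scalar condition already characterizes the ball.

\begin{cor}\label{cor:serrin}
Let $\Omega\subset\R^N$ be a bounded open set with $C^2$ boundary. If $\Omega$ is not a ball, then
\begin{equation}\label{eq:bdry}
|\ds u|>\gamma\,\big(2N|\partial_\eta v|\big)^s\quad\text{at every point of }\partial\Omega,
\end{equation}
and
\begin{equation}\label{eq:flux}
\int_{\partial\Omega}|\ds u|^{1/s}>2N\gamma^{1/s}\,|\Omega| .
\end{equation}
For balls both are equalities. In particular, $\Omega$ is a ball if
\[
|\ds u|\leq\gamma\Big(\frac{2N|\Omega|}{|\partial\Omega|}\Big)^{s}\quad\text{on }\partial\Omega .
\]
\end{cor}

For $s=1$ the two sides of \eqref{eq:main}--\eqref{eq:flux} agree for every $\Omega$, so this rigidity is a nonlocal effect. Integrating \eqref{eq:comp} leads to an isoperimetric inequality.

\begin{cor}\label{cor:rigidity}
Among bounded open sets with given torsional rigidity $\int_\Omega v$, the ball has the least fractional torsional rigidity $\int_\Omega u$. Every minimizer is a ball up to a set of measure zero.
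\end{cor}

Our second theorem gives a $P$-function in the plane.

\begin{thm}\label{main2}
Let $s\in(0,1)$, let $\Omega\subset\R^2$ be a bounded open set, and put
\[
P:=|\nabla w|^2-w\Delta w .
\]
Then
\begin{equation}\label{eq:P}
\Delta P\geq 2s\,\Big|\nabla^2w-\tfrac12(\Delta w)\,\mathrm{Id}\Big|^2\quad\text{in }\Omega .
\end{equation}
Suppose in addition that $\partial\Omega$ is $C^2$, and define $R$ by $\max_{\partial\Omega}|\ds u|=\gamma(2R)^s$. Then
\begin{equation}\label{eq:modica}
|\nabla w|^2+4w\leq4R^2\quad\text{in }\Omega
\end{equation}
and
\begin{equation}\label{eq:wein}
\int_\Omega u\leq\frac{\gamma R^{2s}}{1+s}\,|\Omega| .
\end{equation}
Equality holds in \eqref{eq:wein} if and only if $\Omega$ is a disc.
\end{thm}

For $s=1$ we have $w=4v$, and $P=16(|\nabla v|^2+v)$ is Weinberger's function. Together with the Pohozaev identity, \eqref{eq:wein} gives a proof of the planar fractional Serrin theorem in Weinberger's manner; see Remark \ref{rem:serrin}.

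The method also works in exterior sets, where the equilibrium potential takes the place of the torsion function. For a compact set $K\subset\R^N$ and $p>0$, put
\begin{align*}
\Cp_p(K)&:=\Big(\inf_\nu\iint|x-y|^{-p}\,d\nu(x)\,d\nu(y)\Big)^{-1/p},\\
\Cp_0(K)&:=\exp\Big(\sup_\nu\iint\log|x-y|\,d\nu(x)\,d\nu(y)\Big),
\end{align*}
where $\nu$ ranges over the probability measures on $K$. These quantities scale like lengths, and $\Cp_{N-2}(\overline{B_1})=1$.

\begin{thm}\label{main3}
Let $N\geq2$ and $N-2<p<N$. Every compact set $K\subset\R^N$ satisfies
\begin{equation}\label{eq:cap}
\Cp_p(K)\leq\Cp_p(\overline{B_1})\,\Cp_{N-2}(K).
\end{equation}
If $\Cp_{N-2}(K)>0$, equality holds if and only if $K$ is the union of a closed ball and a polar set.
\end{thm}

Polar sets are meant in the classical sense, that is, for the Laplacian. For $N=2$ and $p=1$, inequality \eqref{eq:cap} reads
\[
\Cp_1(K)\leq\frac2\pi\,\Cp_0(K).
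\]
Thus, among planar conductors of given logarithmic capacity, the disc has the largest electrostatic capacity. P\'olya and Szeg\H{o} conjectured this in \cite{PS}. Clark and Laugesen \cite{CL} list it as open and place it in a family of conjectures on ratios of Riesz capacities, to which \eqref{eq:cap} belongs. We know of no earlier proof.

The idea of the proofs is simple. Given $x_0\in\Omega$, we choose the ball $B$ whose torsion function has the same value and gradient at $x_0$ as $u$. In general $B$ is not contained in $\Omega$. We can nevertheless represent $u$ by the Green and Poisson kernels of $B$, and both error terms have a sign, because $u\geq0$ and $\hl u\leq1$ in all of $\R^N$. In $u$ itself the two errors have opposite signs. After multiplying by $(R^2-|x-c|^2)^{1-s}$ and taking the classical Laplacian, they have the \emph{same} sign.

Several ingredients come from earlier work. The kernels are those of M.~Riesz \cite{Ri}. The multiplier is known to turn the singular $s$-harmonic functions of the ball into harmonic functions \cite{Hm,AJS}. Comparison with a model solution that changes from point to point is an old device, used for instance by Ahlfors \cite{Ah}. The expression $|\nabla w|^2-w\Delta w$ was introduced by Miranda \cite{Mi} for planar biharmonic functions.

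\begin{rem}
We obtain a $P$-function only for $N=2$. For $N\geq3$, Corollary \ref{cor:serrin} complements the theorem of \cite{FJ} but does not imply it, since it replaces constancy of $\ds u$ by a specific upper bound. We also do not treat general right hand sides $f(u)$.
\end{rem}

Section \ref{s:defs} fixes notation and recalls the kernels of the ball. Their sign properties are derived in Section \ref{s:kernels}. Theorem \ref{main} and its corollaries are proved in Section \ref{s:main}, Theorem \ref{main2} in Section \ref{s:plane} and Theorem \ref{main3} in Section \ref{s:ext}. One elementary computation is left to the Appendix.

\section{Definitions and Notation}\label{s:defs}
We write $B_R(c)$ for an open ball, $B_R=B_R(0)$, and $\delta(x)=\dist(x,\R^N\setminus\Omega)$. Matrices carry the Hilbert--Schmidt norm. For $B=B_R(c)$ we put
\[
q_B(x):=R^2-|x-c|^2,\qquad \psi_B:=\gamma\,(q_B)_+^s .
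\]
Let $\cE$ be the bilinear form of $\hl$ on $H^s(\R^N)$, and let $\cH_0^s(\Omega)$ consist of the functions in $H^s(\R^N)$ that vanish almost everywhere outside $\Omega$. The solution $u$ of \eqref{eq:u} is the minimizer in $\cH_0^s(\Omega)$ of
\[
J(g):=\frac12\cE(g,g)-\int_{\R^N}g .
\]
By the weak maximum principle, $\psi_B\leq u\leq\psi_{B'}$ whenever $B\subset\Omega\subset B'$. By interior regularity, $u\in C^\infty(\Omega)$. Hence $w$ is smooth and positive in $\Omega$. If $\partial\Omega$ is $C^2$, then $u/\delta^s$ extends continuously to $\overline\Omega$ by \cite{RS1}, with boundary values $|\ds u|$.

We need the standard fact that $u$ is a subsolution across the boundary.

\begin{lemma}\label{lem:sub}
We have $\cE(u,\varphi)\leq\int_{\R^N}\varphi$ for every nonnegative $\varphi\in C_c^\infty(\R^N)$.
\end{lemma}

\begin{proof}
For $t>0$ the function $(u-t\varphi)_+$ lies in $\cH_0^s(\Omega)$. Passing to the positive part does not increase $J$. Therefore $J(u)\leq J((u-t\varphi)_+)\leq J(u-t\varphi)$, and we differentiate at $t=0$.
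\end{proof}

The unit ball and its exterior can be treated together. Let $\epsilon\in\{1,-1\}$ and
\[
q(x):=\epsilon\,(1-|x|^2),
\]
so that $\{q>0\}$ is $B_1$ for $\epsilon=1$ and $\R^N\setminus\overline{B_1}$ for $\epsilon=-1$. In the second case we assume $N\geq2$. For $q(x)>0$, the Poisson and Green kernels of $\{q>0\}$ are
\begin{align}
\Pi(x,z)&=c_1\,\frac{q(x)^s}{|q(z)|^s\,|x-z|^{N}}&&\text{if }q(z)<0,\label{eq:Pi}\\
G(x,z)&=c_2\,|x-z|^{2s-N}\int_0^{q(x)q(z)/|x-z|^2}\frac{t^{s-1}}{(1+t)^{N/2}}\,dt&&\text{if }q(z)>0,\label{eq:G}
\end{align}
with positive constants $c_1,c_2$ that depend only on $N$ and $s$. We set $G(x,z)=0$ if $q(z)\leq0$.

We use two classical facts; see \cite{Ri,BGR,La}, and also \cite{Bu} for the first. For $\epsilon=1$, $x\in B_1$ and $g\in C_c^\infty(\R^N)$,
\begin{equation}\label{eq:rep}
g(x)=\int_{B_1}G(x,z)\,\hl g(z)\,dz+\int_{\R^N\setminus B_1}\Pi(x,z)\,g(z)\,dz,
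\end{equation}
and $\int_{B_1}G(x,z)\,dz=\gamma\, q(x)^s$. For $\epsilon=-1$, $|x|>1$ and all $z\neq x$, we have the balayage formula
\begin{equation}\label{eq:bal}
|x-z|^{2s-N}=\frac{G(x,z)}{c_2\kappa}+\int_{B_1}\Pi(x,y)\,|y-z|^{2s-N}\,dy,
\qquad \kappa:=\int_0^\infty\frac{t^{s-1}\,dt}{(1+t)^{N/2}} .
\end{equation}

\section{Sign properties of the Green and Poisson kernels}\label{s:kernels}
Fix $z\in\R^N$. For $\sigma\geq0$, $q(x)>0$ and $x\neq z$, put
\[
b:=q(z),\qquad D=D(x,\sigma):=|x-z|^2+\sigma q(x).
\]
Substituting $t=\sigma q(x)/|x-z|^2$ in \eqref{eq:G}, we can express both kernels through the single function $qD^{-N/2}$:
\begin{equation}\label{eq:both}
q^{1-s}\,\Pi(\cdot,z)=c_1|b|^{-s}\,qD^{-N/2}\Big|_{\sigma=0},\qquad
q^{1-s}\,G(\cdot,z)=c_2\int_0^b\sigma^{s-1}\,qD^{-N/2}\,d\sigma .
\end{equation}
In this section $\nabla$ and $\Delta$ act on $x$.

\begin{lemma}\label{lem:id}
We have
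\[
\Delta\big(qD^{-N/2}\big)=2N\,\frac{\partial}{\partial\sigma}\Big[\sigma(b-\sigma)D^{-N/2-1}\Big].
\]
\end{lemma}

\begin{proof}
Let $m:=1-\epsilon\sigma$. Then $D=m|x|^2-2x\cdot z+|z|^2+\epsilon\sigma$ and $\nabla D=2(mx-z)$. Using $|x|^2=1-\epsilon q$ and $|z|^2=1-\epsilon b$, we find
\begin{gather*}
\Delta q=-2N\epsilon,\qquad\Delta D=2Nm,\qquad |\nabla D|^2=4\big(mD-\sigma(b-\sigma)\big),\\
\nabla q\cdot\nabla D=-2\big(\epsilon D-mq+b-2\sigma\big).
\end{gather*}
Hence, for every $j>0$,
\begin{equation}\label{eq:Dj}
\Delta D^{-j}=2j(2j+2-N)\,mD^{-j-1}-4j(j+1)\,\sigma(b-\sigma)D^{-j-2}.
\end{equation}
With $j=N/2$ we obtain
\begin{align*}
\Delta(qD^{-j})&=-2N\epsilon D^{-j}+2N(\epsilon D-mq+b-2\sigma)D^{-j-1}\\
&\qquad+2Nmq\,D^{-j-1}-N(N+2)\,q\,\sigma(b-\sigma)D^{-j-2}\\
&=2N\Big[(b-2\sigma)D^{-j-1}-(j+1)\,q\,\sigma(b-\sigma)D^{-j-2}\Big].
\end{align*}
Since $\partial_\sigma D=q$, this is the claim.
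\end{proof}

\begin{prop}\label{prop:signs}
Let $q(x)>0$ and $z\neq x$. If $q(z)<0$, then
\[
A(x,z):=-\Delta\big(q^{1-s}\Pi(\cdot,z)\big)(x)=2Nc_1\,\frac{|q(z)|^{1-s}}{|x-z|^{N+2}}>0 .
\]
If $q(z)>0$, then
\[
\Lambda(x,z):=\Delta\big(q^{1-s}G(\cdot,z)\big)(x)=2N(1-s)\,c_2\int_0^b\sigma^{s-1}(b-\sigma)D^{-N/2-1}\,d\sigma>0 .
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:id} in \eqref{eq:both}. The first formula is the case $\sigma=0$. For the second, integrate by parts in $\sigma$. The boundary term $\sigma^s(b-\sigma)D^{-N/2-1}$ vanishes at $0$ and at $b$.
\end{proof}

In the disc one more Laplacian has a sign.

\begin{lemma}\label{lem:plane}
Let $N=2$ and $\epsilon=1$. Then $A(\cdot,z)$ is subharmonic in $B_1$ for $|z|>1$, and $\Lambda(\cdot,z)$ is subharmonic in $B_1\setminus\{z\}$ for $|z|<1$.
\end{lemma}

For $A$ this is clear, since $\Delta|x-z|^{-4}=16|x-z|^{-6}$. The statement on $\Lambda$ is proved in the Appendix.

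We now transfer these signs to $u$. The ball in the next statement need not be contained in $\Omega$.

\begin{prop}\label{prop:ball}
Let $\Omega$ be a bounded open set, let $x_0\in\Omega$, and let $B$ be any ball containing $x_0$. Then
\begin{equation}\label{eq:lin}
-\Delta\big(q_B^{1-s}u\big)(x_0)\geq2N\gamma ,
\end{equation}
and equality implies $u=\psi_B$ almost everywhere. If $N=2$, then also
\begin{equation}\label{eq:lin4}
\Delta^2\big(q_B^{1-s}u\big)(x_0)\leq0 .
\end{equation}
\end{prop}

\begin{proof}
Replacing $u$ by $R^{-2s}u(c+R\,\cdot)$, we may assume that $B=B_1$ and $q_B=q$. Let $u_k\in C_c^\infty(\R^N)$ be the convolution of $u$ with a nonnegative mollifier supported in $B_{1/k}$, and put $\mu_k:=1-\hl u_k$. Then $u_k\geq0$, and $\mu_k\geq0$ by Lemma \ref{lem:sub}. For large $k$, $\mu_k$ vanishes in a fixed neighbourhood of $x_0$. By \eqref{eq:rep},
\begin{equation}\label{eq:repk}
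q^{1-s}u_k=\gamma q-\int_{B_1}q^{1-s}G(\cdot,z)\,\mu_k(z)\,dz+\int_{\R^N\setminus B_1}q^{1-s}\,\Pi(\cdot,z)\,u_k(z)\,dz\quad\text{in }B_1 .
\end{equation}
For $x$ near $x_0$ and $z$ away from $x_0$, \eqref{eq:both} shows that the $x$-derivatives of the two kernels are bounded by $C$ and $C|q(z)|^{-s}$, respectively. We may therefore differentiate under the integral signs, which gives
\begin{equation}\label{eq:deficit}
-\Delta(q^{1-s}u_k)(x_0)=2N\gamma+\int_{B_1}\Lambda(x_0,z)\mu_k(z)\,dz+\int_{\R^N\setminus B_1}A(x_0,z)u_k(z)\,dz .
\end{equation}
Both integrals are nonnegative by Proposition \ref{prop:signs}. Since $u_k\to u$ smoothly near $x_0$, \eqref{eq:lin} follows. If $N=2$, we apply $\Delta^2$ to \eqref{eq:repk} and obtain \eqref{eq:lin4} in the same way from Lemma \ref{lem:plane}.

Suppose that equality holds in \eqref{eq:lin}. Then both integrals in \eqref{eq:deficit} tend to zero. From the second we get $u=0$ almost everywhere outside $B_1$, so $u\in\cH^s_0(B_1)$. On compact subsets of $B_1$ the function $\Lambda(x_0,\cdot)$ has a positive lower bound. From the first integral we thus get $\mu_k\to0$ in $L^1_{\rm loc}(B_1)$, which means $\hl u=1$ in $B_1$. By uniqueness, $u=\psi_{B_1}$.
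\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x_0\in\Omega$. Define the osculating ball $B=B_R(c)$ by
\[
c:=x_0+\tfrac12\nabla w(x_0),\qquad R^2:=w(x_0)+\tfrac14|\nabla w(x_0)|^2 .
\]
Then $q_B(x_0)=w(x_0)>0$ and $\nabla q_B(x_0)=\nabla w(x_0)$. In particular $x_0\in B$ and $w-q_B=O(|x-x_0|^2)$. Therefore
\[
\frac1\gamma\,q_B^{1-s}u=q_B\Big(1+\frac{w-q_B}{q_B}\Big)^s=(1-s)q_B+sw+O(|x-x_0|^4).
\]
All functions here are smooth near $x_0$, so the remainder has zero Laplacian at $x_0$. Hence \eqref{eq:lin} becomes
\[
2N(1-s)-s\Delta w(x_0)\geq2N,
\]
which is \eqref{eq:main}.

If equality holds at $x_0$, then $u=\psi_B$ almost everywhere by Proposition \ref{prop:ball}. Since $u>0$ in $\Omega$ and $u=0$ almost everywhere outside $\Omega$, the sets $\Omega$ and $B$ differ by a null set.

To prove \eqref{eq:comp}, exhaust $\Omega$ by smooth open sets $\Omega_k\subset\subset\Omega$. Their classical torsion functions $v_k$ increase to $v$. By \eqref{eq:main}, $w-2Nv_k$ is superharmonic in $\Omega_k$, and it is positive on $\partial\Omega_k$. Thus $w\geq2Nv_k$, and in the limit $w\geq2Nv$. If equality holds at some point, then the nonnegative superharmonic function $w-2Nv$ vanishes on a component of $\Omega$. There \eqref{eq:main} is an equality, and we are in the previous case.
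\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:serrin}]
For a ball we have $w=2Nv$, which gives the equalities. Now let $\Omega$ be a $C^2$ set that is not a ball. Then it does not agree with a ball up to a null set either. By Theorem \ref{main}, the function $w-2Nv\in C(\overline\Omega)$ is positive and superharmonic in $\Omega$, and it vanishes on $\partial\Omega$. The classical Hopf lemma gives, for each $x\in\partial\Omega$,
\[
0<\lim_{t\to0^+}\frac{(w-2Nv)(x-t\eta(x))}{t}=\Big(\frac{|\ds u(x)|}{\gamma}\Big)^{1/s}-2N|\partial_\eta v(x)| .
\]
This is \eqref{eq:bdry}. Since $\int_{\partial\Omega}|\partial_\eta v|=|\Omega|$, integration gives \eqref{eq:flux}. The last assertion follows from \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
Let $B$ be a ball whose torsion function $v_B$ satisfies $\int_Bv_B=\int_\Omega v$. We have $\psi_B=\gamma(2Nv_B)^s$. By \eqref{eq:comp} and its equality case, it suffices to show that
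\begin{equation}\label{eq:chiti}
\int_\Omega v^s\geq\int_Bv_B^s .
\end{equation}
This is a standard comparison in the manner of Chiti \cite{Ch}. Write
\[
m(t):=|\{v>t\}|=|B_1|\,r(t)^N,
\]
and define $m_B$ and $r_B$ likewise. Talenti's inequality \cite{Ta} states that $-m'\geq N^2|B_1|^{2/N}m^{1-2/N}$ almost everywhere in $(0,\sup v)$. Hence $r(t)^2+2Nt$ is nonincreasing there, whereas $r_B(t)^2=(r_B(0)^2-2Nt)_+$. It follows that there is $t_0\geq0$ with $m\geq m_B$ on $(0,t_0)$ and $m\leq m_B$ on $(t_0,\infty)$.

Moreover $\int_0^\infty(m-m_B)\,dt=0$. If $t_0=0$, this forces $m=m_B$ almost everywhere. Otherwise
\[
\int_\Omega v^s-\int_Bv_B^s=s\int_0^\infty\big(t^{s-1}-t_0^{s-1}\big)(m-m_B)\,dt\geq0 .
\]
In both cases \eqref{eq:chiti} holds.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s:plane}
In this section $N=2$, and we write $Z:=\nabla^2w-\frac12(\Delta w)\,\mathrm{Id}$. We first derive a fourth order inequality and find the boundary values of $P$.

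\begin{lemma}\label{lem:four}
We have $w\Delta^2w\leq2(1-s)|Z|^2$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $x_0\in\Omega$ and $\lambda:=-\frac14\Delta w(x_0)$. By Theorem \ref{main}, $\lambda\geq1$. Let $B$ be the osculating ball of $w/\lambda$ at $x_0$, defined as in Section \ref{s:main}. Then $Q:=\lambda q_B$ has the same value, gradient and Laplacian at $x_0$ as $w$. With $\xi=x-x_0$ we thus have
\[
w-Q=Y(\xi)+O(|\xi|^3),\qquad Y(\xi):=\tfrac12Z(x_0)\xi\cdot\xi .
\]
Consequently
\[
\frac{\lambda^{1-s}}{\gamma}\,q_B^{1-s}u=Q\Big(1+\frac{w-Q}{Q}\Big)^s=(1-s)Q+sw-\frac{s(1-s)}{2w(x_0)}\,Y^2+O(|\xi|^5).
\]
The polynomial $Y$ is harmonic, so $\Delta(Y^2)=2|Z(x_0)\xi|^2$ and $\Delta^2(Y^2)=4|Z(x_0)|^2$. Now \eqref{eq:lin4} gives
\[
s\Delta^2w(x_0)-\frac{2s(1-s)}{w(x_0)}\,|Z(x_0)|^2\leq0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bv}
If $\partial\Omega$ is $C^2$, then $P$ extends continuously to $\overline\Omega$, with $P=(|\ds u|/\gamma)^{2/s}$ on $\partial\Omega$.
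\end{lemma}

\begin{proof}
Let $x_k\in\Omega$ with $x_k\to\bar x\in\partial\Omega$. Put $d_k:=\delta(x_k)$ and $u_k(y):=d_k^{-s}u(x_k+d_ky)$. Since $u\leq C\delta^s$, we have $0\leq u_k\leq C(1+|y|)^s$ in $\R^2$. Also $\hl u_k=d_k^s$ in $B_1$. By interior estimates, $(u_k)$ is bounded in $C^3(B_{1/2})$.

The continuity of $u/\delta^s$ on $\overline\Omega$ gives
\[
u_k(y)\to|\ds u(\bar x)|\,\big(1-y\cdot\eta(\bar x)\big)^s\qquad\text{for }y\in B_{1/2},
\]
and the convergence therefore holds in $C^2(B_{1/2})$. The limit is positive by Corollary \ref{cor:serrin}. Hence $w_k:=(u_k/\gamma)^{1/s}=d_k^{-1}w(x_k+d_k\,\cdot)$ converges in $C^2$ to an affine function of slope $(|\ds u(\bar x)|/\gamma)^{1/s}$. The claim follows from
\[
P(x_k)=|\nabla w_k(0)|^2-w_k(0)\Delta w_k(0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In $\Delta P$ the third derivatives of $w$ cancel, and
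\[
\Delta P=2|\nabla^2w|^2-(\Delta w)^2-w\Delta^2w=2|Z|^2-w\Delta^2w .
\]
So Lemma \ref{lem:four} yields \eqref{eq:P}.

Now let $\partial\Omega$ be $C^2$. By \eqref{eq:main}, the maximum principle and Lemma \ref{lem:bv},
\[
|\nabla w|^2+4w\leq P\leq4R^2,
\]
which is \eqref{eq:modica}. For $t>0$ define
\[
H(t):=\frac{s}{1+s}\int_0^1t\,\big((1-\tau)t+\tau R^2\big)^{s-1}\,d\tau .
\]
The integrand is increasing in $t$, so $H>0$ and $H'\geq0$. Moreover
\[
(R^2-t)H(t)=\frac{t\,(R^{2s}-t^s)}{1+s}.
\]
Hence $H(0^+)=0$ and
\[
(R^2-t)H'(t)=H(t)+\frac{R^{2s}}{1+s}-t^s .
\]
For $\theta>0$ the function $(H(w)-H(\theta))_+$ has compact support in $\Omega$. Integrating by parts and using \eqref{eq:modica}, we get
\begin{align*}
\int_\Omega\big(H(w)-H(\theta)\big)_+(-\Delta w)&=\int_{\{w>\theta\}}H'(w)|\nabla w|^2\\
&\leq4\int_{\{w>\theta\}}\Big(H(w)+\frac{R^{2s}}{1+s}-w^s\Big).
\end{align*}
Letting $\theta\to0$ gives
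\[
\frac14\int_\Omega H(w)\,(-\Delta w-4)\leq\frac{R^{2s}}{1+s}\,|\Omega|-\frac1\gamma\int_\Omega u .
\]
By Theorem \ref{main} the left hand side is positive unless $\Omega$ is a disc. For a disc, direct integration gives equality in \eqref{eq:wein}.
\end{proof}

\begin{rem}\label{rem:serrin}
The Pohozaev identity of Ros-Oton and Serra \cite{RS2} states that
\[
(N+2s)\int_\Omega u=\Gamma(1+s)^2\int_{\partial\Omega}|\ds u|^2\,x\cdot\eta .
\]
For $N=2$ we have $\gamma=4^{-s}\Gamma(1+s)^{-2}$. If $|\ds u|\equiv\gamma(2R)^s$, the right hand side equals $2\gamma R^{2s}|\Omega|$. Then equality holds in \eqref{eq:wein}, and $\Omega$ is a disc. This recovers the planar case of \cite[Theorem 1.1]{FJ} without moving planes and without the hypothesis $u/\delta^s\in C^1(\overline\Omega)$.
\end{rem}

\section{Exterior sets and proof of Theorem \ref{main3}}\label{s:ext}
Let $N\geq2$, write $p=N-2s$ with $s\in(0,1)$, and use the kernels of Section \ref{s:defs} with $\epsilon=-1$. Let $K$ be compact with $\Cp_p(K)>0$. By Frostman's theorem \cite[Chapter II]{La}, there is a positive measure $\nu$ on $K$ of total mass $\Cp_p(K)^p$ whose potential
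\[
V(x):=\int|x-z|^{-p}\,d\nu(z)
\]
satisfies $V\leq1$ in $\R^N$, with $V=1$ on $K$ outside a set of zero $p$-capacity. Put $U:=1-V\geq0$. Since $p>N-2$,
\begin{equation}\label{eq:DU}
\Delta U<0\quad\text{in }\R^N\setminus K .
\end{equation}
In particular $U$ has no local minimum in $\R^N\setminus K$, so $0<U<1$ there.

The model is the increasing bijection $F:(1,\infty)\to(0,1)$,
\[
F(r):=\frac1\kappa\int_0^{r^2-1}\frac{t^{s-1}\,dt}{(1+t)^{N/2}},\qquad F'(r)=\frac2\kappa\,(r^2-1)^{s-1}r^{1-N}.
\]
Multiplying \eqref{eq:bal} by $|z|^p$ and letting $|z|\to\infty$, we see that $\int_{B_1}\Pi(x,y)\,dy=1-F(|x|)$. Integrating \eqref{eq:bal} against $\nu$ then gives
\begin{equation}\label{eq:repext}
U(x)-F(|x|)=\int_{B_1}\Pi(x,y)\,U(y)\,dy-\frac1{c_2\kappa}\int_{\{|z|>1\}}G(x,z)\,d\nu(z)\qquad\text{for }|x|>1 .
\end{equation}
For $K=\overline{B_1}$ the right hand side vanishes. Thus $1-F(|x|)$ is the equilibrium potential of the unit ball, and $r^p(1-F(r))\to\Cp_p(\overline{B_1})^p$ as $r\to\infty$. This limit equals $2/(p\kappa)$, which is $2/\pi$ for $N=2$ and $p=1$.

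For general $K$ we define
\[
\rho:=F^{-1}\circ U:\R^N\setminus K\to(1,\infty),\qquad h(r):=\int_1^rt^{1-N}\,dt .
\]
Since $|x|^pV(x)\to\Cp_p(K)^p$, we have
\begin{equation}\label{eq:asym}
\lim_{|x|\to\infty}\frac{|x|}{\rho(x)}=R_p:=\frac{\Cp_p(K)}{\Cp_p(\overline{B_1})}.
\end{equation}
The next statement is the exterior counterpart of \eqref{eq:main}.

\begin{thm}\label{thm:ext}
The function $h(\rho)$ is superharmonic in $\R^N\setminus K$. If its Laplacian vanishes at one point, then $K$ contains a closed ball of radius $R_p$.
\end{thm}

\begin{proof}
Write $h(\rho)=\Theta(U)$, where $\Theta:=h\circ F^{-1}$ is smooth on $(0,1)$ and
\[
\Theta'(F(r))=\frac{h'(r)}{F'(r)}=\frac\kappa2\,(r^2-1)^{1-s}>0 .
\]
Let $x_0\notin K$. If $\nabla\rho(x_0)=0$, then $\Delta h(\rho)(x_0)=\Theta'(U(x_0))\Delta U(x_0)<0$ by \eqref{eq:DU}.

If $\nabla\rho(x_0)\neq0$, we translate and dilate $K$ so that $\rho(x_0)=|x_0|$ and $\nabla\rho(x_0)=x_0/|x_0|$. This is possible because $U$ and $\rho$ transform by composition under these maps. Then $|x_0|>1$ and $U-F(|x|)=O(|x-x_0|^2)$. By Taylor's formula,
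\[
h(\rho)=h(|x|)+\frac\kappa2\,q^{1-s}\,\big(U-F(|x|)\big)+O(|x-x_0|^4).
\]
The first term is harmonic. In the second we insert \eqref{eq:repext}. Since $\nu$ has compact support away from $x_0$, we may differentiate under the integral signs. Proposition \ref{prop:signs} gives
\[
-\Delta h(\rho)(x_0)=\frac\kappa2\int_{B_1}A(x_0,y)\,U(y)\,dy+\frac1{2c_2}\int_{\{|z|>1\}}\Lambda(x_0,z)\,d\nu(z)\geq0 .
\]

If this vanishes, then $U=0$ almost everywhere in $B_1$ and $\nu(\{|z|>1\})=0$. As $U>0$ on the open set $B_1\setminus K$, that set is empty, and so $\overline{B_1}\subset K$. By \eqref{eq:repext} we also have $\rho(x)=|x|$ for large $|x|$. Hence $R_p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $\Cp_p(K)=0$, then \eqref{eq:cap} is trivial, and it is strict when $\Cp_{N-2}(K)>0$. So let $\Cp_p(K)>0$. A measure on $K$ of finite $p$-energy has finite Newtonian (or logarithmic) energy. Hence $C:=\Cp_{N-2}(K)>0$, and we have to show that $R_p\leq C$.

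Let $E$ be the unbounded component of $\R^N\setminus K$. For $N=2$, let $g$ be the Green function of $E$ with pole at infinity. For $N\geq3$, let $1-(N-2)g$ be the Newtonian capacitary potential of $K$. In both cases $g$ is harmonic in $E$, is bounded near $K$, and tends to zero at all points of $\partial E$ outside a polar set. Moreover $g(x)=h(|x|/C)+o(|x|^{2-N})$ as $|x|\to\infty$.

By Theorem \ref{thm:ext} and \eqref{eq:asym}, the function $\zeta:=h(\rho)-g$ is superharmonic in $E$, and
\begin{equation}\label{eq:zeta}
\zeta(x)=|x|^{2-N}\Big(\int_{R_p}^{C}t^{N-3}\,dt+o(1)\Big)\quad\text{as }|x|\to\infty .
\end{equation}
Since $h(\rho)>0$, $\zeta$ is bounded from below and has nonnegative lower limit on $\partial E$ outside a polar set. For $N\geq3$ it tends to zero at infinity, and for $N=2$ the point at infinity is polar. The extended minimum principle therefore gives $\zeta\geq0$. By \eqref{eq:zeta}, $R_p\leq C$, which is \eqref{eq:cap}.

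Suppose now that $R_p=C$. If $\zeta$ were positive in $E$, the minimum principle outside a large ball would give $\zeta\geq c|x|^{2-N}$ there for some $c>0$, contrary to \eqref{eq:zeta}. So $\zeta\equiv0$ by the strong minimum principle. By Theorem \ref{thm:ext}, $K$ contains a closed ball $\overline B$ of radius $C$.

The sets $\overline B\subset K$ then have the same classical capacity. By uniqueness they have the same classical equilibrium measure. Its potential is constant on $K$ outside a polar set, and it is strictly smaller outside $\overline B$ than on $\overline B$. Hence $K\setminus\overline B$ is polar.

Conversely, polar sets are not charged by measures of finite energy for either kernel. Adding one to a closed ball changes neither capacity, so equality holds.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:plane}]
It remains to treat $\Lambda$. Let $x\neq z$ be points of the unit disc, viewed as complex numbers. By Proposition \ref{prop:signs} and \eqref{eq:Dj} with $j=N=2$, $\Delta\Lambda(\cdot,z)(x)$ is a positive multiple of
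\[
I:=\int_0^b\sigma^{s-1}(b-\sigma)\,\big[2(1-\sigma)D-3\sigma(b-\sigma)\big]\,D^{-4}\,d\sigma .
\]
Put $a:=q(x)$, $d:=|x-z|^2$ and $e:=d+ab=|1-x\bar z|^2$, and set
\[
k:=\frac{ab}{e}\in(0,1),\qquad r:=|z|\sqrt{\frac de},\qquad\beta:=\frac{b^2}{e}.
\]
From $d/e=1-k$ and $b=(1-x\bar z)+(x-z)\bar z$ we get
\begin{equation}\label{eq:constraints}
r^2\leq1-k,\qquad\beta\leq(1+r)^2 .
\end{equation}
We substitute $y=e\sigma/(bD)\in(0,1)$ and write $L:=1-ky$. Then
\[
D=\frac dL,\qquad\sigma=\frac{bd}{e}\,\frac yL,\qquad b-\sigma=b\,\frac{1-y}{L},\qquad1-\sigma=\frac{1-y+r^2y}{L},\qquad
\frac{\partial\sigma}{\partial y}=\frac{bd}{eL^2}.
\]
It follows that $I$ is a positive multiple of $2M_0+2r^2M_1-3\beta M_2$, where
\[
M_0:=\int_0^1\frac{y^{s-1}(1-y)^2}{L^{s}}\,dy,\qquad
M_1:=\int_0^1\frac{y^{s}(1-y)}{L^{s}}\,dy,\qquad
M_2:=\int_0^1\frac{y^{s}(1-y)^2}{L^{s}}\,dy .
\]
The mean of $1-y$ with respect to the weight $y^s(1-y)$ is $2/(s+3)$. Since $L^{-s}$ is increasing and $1-y$ is decreasing, Chebyshev's integral inequality gives
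\[
2M_1\geq(s+3)M_2 .
\]
Next,
\[
\frac{\partial}{\partial y}\Big[y^s(1-y)^2L^{1-s}\Big]=\frac{y^{s-1}(1-y)}{L^{s}}\,\Big[s(1-y)-2(1-k)y-3ky(1-y)\Big].
\]
Integrating over $(0,1)$ and using \eqref{eq:constraints}, we obtain
\[
sM_0=2(1-k)M_1+3kM_2\geq\big(3+s(1-k)\big)M_2\geq(3+sr^2)M_2 .
\]
Altogether,
\begin{align*}
2M_0+2r^2M_1-3\beta M_2&\geq\Big[\frac6s+(s+5)r^2-3(1+r)^2\Big]M_2\\
&=\Big[3(1-r)^2+(1-s)\Big(\frac6s-r^2\Big)\Big]M_2>0 .\qedhere
\end{align*}
\end{proof}

\end{document}
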